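\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bP}{\mathbf{P}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
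\numberwithin{equation}{section}

\begin{document}

\title[Optimal rate in the $q$-Marchenko-Pastur law]{The optimal rate in the $q$-deformed Marchenko-Pastur law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the distance between the little $q$-Laguerre unitary ensemble and the $q$-deformed Marchenko-Pastur law of Byun, Jung and Mazzuca. The counting function predicted by this law differs by at most an absolute constant from the expected counting function, and from that of the zeros of the little $q$-Laguerre polynomial. The maximal deviation of the random counting function is $\frac1\pi(\log\cN-\frac34\log\log\cN)$, up to an error with uniform exponential tails, where $\cN$ is an explicit effective size. These estimates hold for every system size $N$, every $q\in(0,1)$ and every Laguerre parameter $\alpha\ge0$. By degeneration, they give tightness of the recentred maximum of the counting function for the classical Laguerre and Gaussian unitary ensembles. The main tool is an operator inequality which compares an orthogonal polynomial ensemble with a log-correlated Gaussian field.
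\end{abstract}

\maketitle

\section{Introduction and main results}

The Marchenko-Pastur law \cite{MP67} predicts how many eigenvalues of a large Wishart matrix lie below a given level. The error in this prediction behaves like a log-correlated field, and the conjectures of \cite{FHK12,FS16} suggest that its maximum is $\frac1\pi(\log N-\frac34\log\log N)$ up to a tight random term.

Byun, Jung and Mazzuca \cite{BJM26} recently found the analogue of this law for a discrete $q$-deformation of the Laguerre unitary ensemble (LUE). In the regime $q=e^{-\lambda/N}$, their main theorem shows that three objects converge weakly to it:
\begin{itemize}
\item[(A)] \textbf{the averaged density};
\item[(B)] \textbf{the empirical measure};
\item[(C)] \textbf{the zero distribution of the orthogonal polynomials}.
\end{itemize}
In this work, we replace each of these limits by a sharp estimate in the Kolmogorov distance. No scaling of the parameters is assumed, and all constants are absolute.

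\subsection{The $q$-LUE and its limiting law revisited}
Let $N\ge1$, $q\in(0,1)$ and $\alpha\ge0$, and write
\[
\tau=\log(1/q),\qquad s=q^N,\qquad u=q^\alpha .
\]
Up to a constant, the Jackson measure with weight $x^\alpha(qx;q)_\infty$ is the measure $\omega$ on $\{1,q,q^2,\dots\}$ given by $\omega(\{q^k\})=(uq)^k/(q;q)_k$. The \emph{$q$-LUE} is the random configuration $\{x_j\}_{j=1}^N$ with law proportional to
\begin{equation}\label{OPE}
\prod_{1\le j<k\le N}(x_j-x_k)^2\prod_{j=1}^N\omega(dx_j).
\end{equation}
The monic orthogonal polynomials $p_n$ of $\omega$ are the little $q$-Laguerre polynomials. They satisfy $xp_n=p_{n+1}+b_np_n+a_n^2p_{n-1}$, where \cite[Section 14.20]{KLS10}
\begin{equation}\label{recurrence}
a_n^2=uq^{2n-1}(1-q^n)(1-uq^n),\qquad b_n=q^n(1-uq^{n+1})+uq^n(1-q^n).
\end{equation}
We denote the zeros of $p_N$ by $\xi_1,\dots,\xi_N$.

The \emph{$q$-deformed Marchenko-Pastur law} is the probability density
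\begin{equation}\label{rho}
\rho(x)=\frac{\theta(x)}{\pi N\tau x},\qquad \theta(x)=\arccos\frac{s(1+u)-x}{2s\sqrt{u(1-x)}},\qquad 0<x<1,
\end{equation}
where $\arccos$ is extended by $0$ on $[1,\infty)$ and by $\pi$ on $(-\infty,-1]$. By the half-angle formula, this is the density $\rho^{(c)}$ of \cite{BJM26} with $\lambda=N\tau$ and $c=\alpha/N$. Its \emph{band}, where $0<\theta<\pi$, has endpoints
\[
x_\pm=B\pm2A,\qquad A=s\sqrt{u(1-s)(1-us)},\qquad B=s(1+u-2us).
\]
If $s(1+u)<1$, that is, if $\lambda$ exceeds the critical value $\lambda_c$ of \cite{BJM26}, then $(x_+,1)$ is a saturated region, on which $\theta=\pi$.

\subsection{Main results}
Let $F$ be the distribution function of $\rho$, and put
\[
h_N(x):=\#\{j:x_j\le x\}-NF(x).
\]
We define the \emph{effective size} $\cN$ and the function $\fm$ by
\[
\cN:=\min\Big\{N,\ \frac{\sqrt{q^\alpha(1-q^N)}}{\log(1/q)}\Big\},\qquad
\fm(t):=\frac1\pi\Big(\log t-\frac34\log\log t\Big).
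\]

\begin{thm}[\textbf{Optimal rate in the $q$-deformed Marchenko-Pastur law}]\label{main}
There is an absolute constant $C$ such that the following hold for all $N\ge1$, $q\in(0,1)$ and $\alpha\ge0$.
\begin{itemize}
\item[\textup{(A)}] \textup{\textbf{(Averaged density)}} We have $\sup_{x\in\R}|\E h_N(x)|\le C$.
\smallskip
\item[\textup{(B)}] \textup{\textbf{(Empirical measure)}} For either sign and every $r\ge0$,
\[
\PP\Big(\Big|\sup_{x\in\R}\big(\pm h_N(x)\big)-\fm(\cN+3)\Big|>r\Big)\le Ce^{-r/C}.
\]
\item[\textup{(C)}] \textup{\textbf{(Zeros)}} We have $\sup_{x\in\R}\big|\#\{j:\xi_j\le x\}-NF(x)\big|\le C$.
\end{itemize}
\end{thm}

We record two consequences. Let $\mu_N$ be the empirical measure of the $q$-LUE, and let $\nu_{n,N}$ be the normalised zero distribution of $p_n$.

\begin{cor}[\textbf{Double scaling regime}]\label{cor1}
Fix $\lambda>0$, $c\ge0$ and an integer $d\ge0$. Let $q=e^{-\lambda/N}$ and $\alpha=cN+d$, and let $F^{(c)}$ be the distribution function of $\rho^{(c)}$. There is $C=C(\lambda,c,d)$ such that for $N\ge3$ and $n\ge1$,
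\begin{gather*}
\sup_x|\E\mu_N([0,x])-F^{(c)}(x)|\le\frac CN,\\
\sup_x|\nu_{n,N}([0,x])-F^{(c)}(x)|\le C\,\frac{1+|n-N|}N,\\
N\sup_x|\mu_N([0,x])-F^{(c)}(x)|=\frac1\pi\log N-\frac3{4\pi}\log\log N+R_N,
\end{gather*}
where $\PP(|R_N|>r)\le Ce^{-r/C}$ for all $r\ge0$.
\end{cor}

\begin{cor}[\textbf{Classical ensembles}]\label{cor2}
Theorem~\ref{main} \textup{(B)} holds with $\cN=N$ in the following two cases:
\begin{itemize}
\item the LUE with weight $x^\alpha e^{-x}$ and any $\alpha\ge0$, where $F$ is the Marchenko-Pastur law with edges $(\sqrt{N+\alpha}\pm\sqrt N)^2$;
\item the Gaussian unitary ensemble (GUE) with weight $e^{-x^2/2}$, where $F$ is the semicircle law with edges $\pm2\sqrt N$.
\end{itemize}
\end{cor}

\subsection{Discussions and related works}

\begin{rem}[Optimality and range]
Part (B) is two-sided. Part (C) cannot be improved beyond the value of $C$, since $F$ is continuous and the zero counting function has unit jumps. The same is true of (A). Indeed, in the double scaling regime a positive fraction of the particles occupies $O(N)$ lattice sites, so $\E h_N$ has jumps of order one.

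The theorem includes the hard edge $c=0$, the critical point $\lambda=\lambda_c$, and the crossovers near them. The effective size $\cN$ is comparable to $N$ in the double scaling regime, and is smaller when most particles are frozen.
\end{rem}

\begin{rem}[Discrete ensembles]
The closest earlier result is the main theorem of \cite{BJM26}. It gives the three weak limits without rates, together with a large deviation principle which we neither use nor reprove. Byun, Jung and Simm \cite{BJS26} subsequently found the limiting density of the $q$-Jacobi ensemble and the Airy and Bessel limits of its smallest particle. For discrete $\beta$-ensembles on a linear lattice, Guionnet and Huang \cite{GH19} proved rigidity up to factors $N^\epsilon$.
\end{rem}

\begin{rem}[Continuous ensembles]
For the GUE and LUE, the rate $O(1/N)$ in (A) is due to G\"otze and Tikhomirov \cite{GT05}. The leading term $\frac1\pi\log N$ in (B) was found by Claeys, Fahs, Lambert and Webb \cite{CFLW21} for one-cut regular unitary ensembles. Bourgade, Lopatto and Zeitouni \cite{BLZ25} obtained the leading term in the bulk for Wigner matrices and $\beta$-ensembles; see also \cite{LY26} on the rigidity of the LUE.

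Tightness is known for the circular $\beta$-ensembles \cite{CMN18}, and it is noted as open for the Gaussian ensembles in \cite{BLZ25}. Augeri and Zeitouni \cite{AZ25} obtained the second order term for the characteristic polynomial of random Jacobi matrices; see \cite{LNPZ26} for a recent account. To our knowledge, Corollary~\ref{cor2} is new.
\end{rem}

\begin{rem}[Method]
We cut the Jacobi matrix of $\omega$ at level $N$ and estimate the Weyl functions of the two halves by means of a $q$-difference Riccati equation. Such equations are classical for discrete orthogonal polynomials; see e.g. \cite{BB03}. This gives (A) and (C).

For (B), we show that two ensembles with close Weyl functions can be realised on one fermionic Hilbert space, in such a way that the partition function of one counting field is bounded, as an operator, by a constant times that of the other. Operator monotonicity then plays the role of Kahane's inequality \cite{Ka85}. Letting the size of the second ensemble tend to infinity reduces the problem to a theorem of Acosta \cite{Ac14} on Gaussian fields. The resulting Theorem~\ref{local} applies to general orthogonal polynomial ensembles.
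\end{rem}

\begin{rem}[What is not proved]
We do not prove that the error in (B) converges in law. We also do not treat the modulus of the characteristic polynomial, or the $q$-Jacobi ensemble.
\end{rem}

\subsection*{Organisation of the paper}
Section~\ref{S2} contains the estimates on the limiting law and on the Weyl functions. Parts (A) and (C) of Theorem~\ref{main} are proved in Section~\ref{S3}. Section~\ref{S4} develops the comparison with a Gaussian field, and Section~\ref{S5} deduces part (B) and the corollaries. Outside Section~\ref{S4}, the constants in $O(\cdot)$, $\lesssim$ and $\asymp$ are absolute unless stated otherwise. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms, and $\arccot$ takes values in $(0,\pi)$.

\section{The limiting law and the Weyl functions}\label{S2}

\subsection{Local scales}
For $z\notin[x_-,x_+]$, let $\zeta=\zeta(z)$ be the solution of $z=B+A(\zeta+\zeta^{-1})$ with $|\zeta|<1$. In the band we write $x=B+2A\cos\vartheta(x)$ with $0<\vartheta<\pi$. Then $\zeta(x+i0)=e^{-i\vartheta}$, and $\zeta(z)=\int\frac{\sigma_0(dt)}{z-t}$ for the semicircle measure $\sigma_0(dt)=\frac1\pi\sin\vartheta(t)\,dt$. We also set
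\begin{equation}\label{w}
w(z):=|\zeta-\zeta^{-1}|=\frac{|z-x_-|^{1/2}|z-x_+|^{1/2}}{A},\qquad\text{so that}\quad |\zeta'|=\frac{|\zeta|}{Aw}.
\end{equation}

Put $\kappa=us^2/A$. Then $1-B=A(\kappa+\kappa^{-1})$, and $\kappa<1$ if and only if $s(1+u)<1$. In the band,
\[
\kappa-\cos\vartheta=\frac{s(1+u)-x}{2A},\qquad |\kappa-e^{-i\vartheta}|=\frac{s\sqrt{u(1-x)}}{A}.
\]
It follows that $\arg(\kappa-\zeta(x+i0))$ equals $\theta(x)$ on $(0,1)$ and vanishes outside $[0,1]$. Hence $\log(1-\zeta/\kappa)=\frac1\pi\int_0^1\frac{\theta(t)}{t-z}\,dt$, and partial fractions give
\begin{equation}\label{stieltjes}
\int\frac{N\rho(t)}{z-t}\,dt=\frac Nz-\frac1{\tau z}\log\Big(1-\frac{\zeta(z)}\kappa\Big).
\end{equation}

For $x$ in the band, define
\[
\ell_x=\min_\pm|x-x_\pm|,\qquad
\delta_x=\frac{\tau x}{\sin\theta(x)}=\frac{2\tau s\sqrt u\;x\sqrt{1-x}}{\sqrt{(x-x_-)(x_+-x)}},\qquad
\cN_x=\frac{\ell_x}{\delta_x},
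\]
and $I_x=[x-\ell_x/2,x+\ell_x/2]$. Thus $\delta_x$ is the typical spacing of particles or of holes, whichever are rarer. Note that $\ell_x\asymp A\sin^2\vartheta(x)$.

\begin{lem}\label{scales}
\begin{itemize}
\item[\textup{(i)}] We have $\cN\asymp\cN_B\asymp A/(\tau B(1+\kappa))$. In particular, $\tau\lesssim1/\cN$.
\item[\textup{(ii)}] The quantities $t$, $\sin\vartheta(t)$, $\ell_t$ and $\delta_t$ vary by bounded factors for $t\in I_x$.
\item[\textup{(iii)}] We have $\cN_x\lesssim\cN\sqrt{\ell_x/A}$. The integral of $1/\delta_t$ between $x$ and a nearest edge is $O(\cN_x)$.
\end{itemize}
\end{lem}

\begin{proof}
We have $\cN_B=2A/(\tau B\sqrt{1+\kappa^2})$, $B\ge2A$ and $B\asymp s(1-us)$. Thus
\[
\tau\cN_B\asymp\min\Big\{\sqrt{\frac{u(1-s)}{1-us}},\ \frac{1-s}s\Big\}.
\]
If $us\le1/2$, this is comparable to $\min\{\sqrt{u(1-s)},N\tau\}=\tau\cN$. If $us>1/2$, both minima are comparable to $N\tau$. This proves (i). Part (ii) follows from $\ell_x\le\min\{x,1-x\}$.

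Let $t$ lie between $x$ and a nearest edge, and put $r=\ell_t/\ell_x$. At the lower edge, $t\ge rx$ and $1-t\ge1-x$. At the upper edge, $t\ge x$ and $1-t\ge r(1-x)$. In both cases $\delta_t\gtrsim\sqrt r\,\delta_x$. This gives the integral bound. It also gives $\cN_t\lesssim\sqrt r\,\cN_x$, which for $x=B$ is the first claim of (iii).
\end{proof}

We call a measure $\nu$ of mass $N$ on $(0,1]$ \emph{admissible} if
\[
\nu([t,t'])\le1+\tau^{-1}\log(t'/t)\qquad\text{for }0<t\le t'.
\]
We then put $h_\nu(t)=\nu([0,t])-NF(t)$. The counting measure of the $q$-LUE and its expectation are admissible.

\begin{lem}\label{regular}
Let $\nu$ be admissible, let $h=h_\nu$, and let $x$ be in the band.
\begin{itemize}
\item[\textup{(i)}] There is a sign such that $\pm(h(t')-h(t))\ge-C(1+(t'-t)/\delta_x)$ for all $t<t'$ in $I_x$.
\item[\textup{(ii)}] If $t\le x\le B$ or $B\le x\le t$, then $|h(t)|\le|h(x)|+C(1+\cN_x)$.
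\end{itemize}
\end{lem}

\begin{proof}
Recall that $\theta=\arg(\kappa-e^{-i\vartheta})$. Hence $\theta\le(\pi-\vartheta)/2$ if $\kappa\ge1$, and $(\pi-\vartheta)/2\le\theta\le\pi-\vartheta$ if $\kappa<1$.

Suppose that $\kappa\ge1$, or that the nearest edge under consideration is $x_-$. Then $\theta\le2\pi/3$ on $I_x$ and between $x$ and that edge, so $N\rho(t)\lesssim1/\delta_t$ there. Beyond the edge $\rho$ vanishes. Both claims follow from $\nu\ge0$ and Lemma~\ref{scales}.

In the remaining case $\theta\ge\pi/6$ on $I_x\cup[x,1)$. Thus $\frac1{\tau t}-N\rho(t)\lesssim1/\delta_t$ in that part of the band, and this difference vanishes on $(x_+,1)$. Admissibility gives (i) with the minus sign. It also gives $h(t')-h(t)\lesssim1+\cN_x$ for $x\le t\le t'\le1$. Since $h(1)=0$, this implies (ii).
\end{proof}

Let $\mathcal Ph(z)=\frac1\pi\int\frac{\im z}{|z-t|^2}h(t)\,dt$ denote the Poisson integral.

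\begin{lem}\label{tauber}
For every $K\ge1$ there is $K'$ with the following property. Suppose that $\cN\ge K'$, that $\nu$ is admissible, and that $h=h_\nu$ satisfies
\[
|\mathcal Ph(x+iK\delta_x)|\le K+\tfrac1{10}\|h\|_\infty\qquad\text{whenever }\cN_x\ge K.
\]
Then $\|h\|_\infty\le K'$.
\end{lem}

\begin{proof}
Here constants depend on $K$. Choose $K_1$ large in terms of $K$, and then $K_2\ge4K_1$ large. By Lemma~\ref{scales}, the component of $\{x:\cN_x\ge K_2\}$ containing $B$ is a compact interval, and $\cN_x=K_2$ at its endpoints. By Lemma~\ref{regular}~(ii), it contains a point $x$ with $\pm h(x)\ge\|h\|_\infty-C$ for some sign.

By Lemma~\ref{regular}~(i), the same bound holds, with a larger $C$, on an interval of length $2K_1\delta_x$ having $x$ as an endpoint. Its midpoint $y$ satisfies $\cN_y\ge K$, and its harmonic measure from $y+iK\delta_y$ is at least $9/10$. Hence either $\|h\|_\infty\le C$, or
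\[
\tfrac9{10}(\|h\|_\infty-C)-\tfrac1{10}\|h\|_\infty\le K+\tfrac1{10}\|h\|_\infty.\qedhere
\]
\end{proof}

\subsection{Weyl functions}\label{Sweyl}
The following definitions apply to the ensemble \eqref{OPE} for any measure $\omega$ with compact infinite support, and any $A>0$. Let $J$ be multiplication by $x$ on $L^2(\omega)$. Let $e_n$ be the orthonormal polynomials, and let $P$ be the projection onto the span of $e_0,\dots,e_{N-1}$. By Andr\'eief's identity,
\begin{equation}\label{andreief}
\E\prod_{j=1}^N\varphi(x_j)=\det{}_{\operatorname{Ran}P}\big(P\varphi(J)P\big).
\end{equation}

Let $J_-$ and $J_+$ be the compressions of $J$ to $\operatorname{Ran}P$ and to its orthogonal complement, and put $J_0=J_-\oplus J_+$. The eigenvalues of $J_-$ are the $\xi_j$, and
\[
J=J_0+v_-v_+^*+v_+v_-^*,\qquad v_-=a_NA^{-1/2}e_{N-1},\quad v_+=A^{1/2}e_N .
\]
The vector $v_\pm$ is cyclic for $J_\pm$. We write $\sigma_\pm$ for its spectral measure, and call $m_\pm(z)=\int\frac{\sigma_\pm(dt)}{z-t}$ the \emph{Weyl functions}. In terms of $\tilde p_n(z)=\int\frac{p_n(t)}{z-t}\,\omega(dt)$, the standard continued fractions give
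\[
m_-=\frac{a_N^2\,p_{N-1}}{A\,p_N},\qquad \frac1{m_+}=\frac{a_N^2\,\tilde p_{N-1}}{A\,\tilde p_N}.
\]
Put $G=(z-J)^{-1}$, $G_0=(z-J_0)^{-1}$ and $V=(v_-,v_+)$. The resolvent identity yields
\begin{equation}\label{krein}
G-G_0=G_0V\,\mathcal T\,V^*G_0,\qquad \mathcal T=\frac1{1-m_+m_-}\begin{pmatrix}m_+&1\\1&m_-\end{pmatrix}.
\end{equation}

We return to the $q$-LUE, for which $qa_N^2=A^2$. Set $M_+(z)=m_+(z)$ and $M_-(z)=m_-(z/q)$. Both are Stieltjes transforms of positive measures.

\begin{lem}[\textbf{Riccati equation}]\label{riccati}
We have
\begin{equation}\label{ratio}
1-\frac{M_-(z)}\kappa=\prod_{j=1}^N\frac{z-\xi_j}{z-q\xi_j}.
\end{equation}
Moreover, for $N\ge2$ and $\im z>0$,
\begin{equation}\label{ric}
(M_\pm-\zeta)(M_\pm-\zeta^{-1})=(\kappa-M_\pm)\big(M_\pm(q^{\mp1}z)-M_\pm(z)\big).
\end{equation}
\end{lem}

\begin{proof}
The definition of $\omega$ gives $\int f(qt)\,\omega(dt)=\frac1{uq}\int(1-t)f(t)\,\omega(dt)$. Take $f(t)=p_n(t)p_k(t/q)$ with $k<n$, and then $f(t)=p_n(t)/(z-t/q)$. For $n\ge1$ we obtain
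\[
p_n(qz)=q^np_n(z)-\frac{a_n^2}{uq^n}p_{n-1}(z),\qquad
\frac{1-qz}u\,\tilde p_n(qz)=q^n\tilde p_n(z)-\frac{a_n^2}{uq^n}\tilde p_{n-1}(z).
\]
The first identity, with $n=N$ and $z/q$ in place of $z$, is \eqref{ratio}.

Now use $n=N$ and $n=N-1$, and eliminate $p_{N-2}$ by the recurrence. This gives
\[
\binom{p_N(z)}{p_{N-1}(z)}=\frac1{us}\begin{pmatrix}us^2&-a_N^2\\q&B+us^2-z\end{pmatrix}\binom{p_N(z/q)}{p_{N-1}(z/q)}.
\]
The functions $\tilde p_n$ satisfy the same relation up to a scalar factor. Therefore both $\mu=m_-$ and $\mu=1/m_+$ satisfy
\[
\mu(z)=\frac{1+(\kappa-\zeta-\zeta^{-1})\,\mu(z/q)}{\kappa-\mu(z/q)},\qquad \zeta=\zeta(z).
\]
Rearranging gives \eqref{ric}.
\end{proof}

For $\eta=\im z>0$, put
\[
\ve_0(z)=\frac{\tau|z|}\eta,\qquad \ve(z)=\ve_0(z)\Big(1+\frac{|\kappa-\zeta|}w\Big).
\]

\begin{prop}\label{stability}
There are absolute constants $\ve_*,C_0>0$ such that the following hold for $N\ge2$.
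\begin{itemize}
\item[\textup{(i)}] If $\ve_0\le\ve_*$, then $|M-\zeta|+\eta|M'-\zeta'|\lesssim\ve_0|\kappa-\zeta|$ for $M=M_\pm$ and for $M=m_-$.
\item[\textup{(ii)}] If $\ve\le\ve_*$, then
\[
\frac{M_\pm-\zeta}{\kappa-\zeta}=\pm\frac{\tau z\zeta'}{\zeta-\zeta^{-1}}+O(\ve_0\ve).
\]
\item[\textup{(iii)}] If $\cN_x\ge1$ and $\delta_x\le\eta\le2B$, then $\ve(x+i\eta)\lesssim(\delta_x/\eta)^{1/2}$.
\item[\textup{(iv)}] If $\re z\in I_x$ and $C_0\delta_x\le\eta\le\ell_x$, then
\[
|m_\pm(z)-\zeta(z)|\le C_0\sin\vartheta(x)\Big(\frac{\delta_x}{\ell_x}+\frac{\delta_x^2}{\eta^2}\Big).
\]
\end{itemize}
\end{prop}

\begin{proof}
(i) Let $M=M_\pm$. The Stieltjes representation gives $|M(q^{\mp1}z)-M(z)|\le4\ve_0|\im M|$. Since $\im M<0<\im\zeta^{-1}$, we have $|M-\zeta^{-1}|\ge|\im M|$. By \eqref{ric}, $|M-\zeta|\le4\ve_0|\kappa-M|$, and therefore $|M-\zeta|\lesssim\ve_0|\kappa-\zeta|$.

We also have
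\begin{equation}\label{pick}
\eta|\zeta'|\le|\im\zeta|\le\min\{w,|\kappa-\zeta|\}.
\end{equation}
In particular, $|\kappa-\zeta|$ varies by a bounded factor on the disc of radius $\eta/2$ about $z$, and so does $\ve_0$. Cauchy's estimates on this disc, applied to $M-\zeta$ and to $\zeta$, give
\begin{equation}\label{shift}
M_\pm(q^{\mp1}z)-M_\pm(z)=\pm\tau z\zeta'+O(\ve_0^2|\kappa-\zeta|).
\end{equation}
Since $m_-(z)=M_-(qz)$, the bound on $|M-\zeta|$ extends to $M=m_-$. The derivative bounds follow from Cauchy's estimate.

(ii) By (i), $\kappa-M=(\kappa-\zeta)(1+O(\ve_0))$ and $M-\zeta^{-1}=(\zeta-\zeta^{-1})(1+O(\ve))$. Insert these and \eqref{shift} into \eqref{ric}, and use $\tau|z\zeta'|\le\ve_0w$.

(iii) Let $z=x+i\eta$. By \eqref{w}, $w\ge\max\{2\sin\vartheta(x),\sqrt{2\eta/A}\}$ and
\[
|\zeta(z)-\zeta(x+i0)|\le\sqrt{2\eta/A}\le w.
\]
Hence
\begin{equation}\label{kw}
\frac{|\kappa-\zeta|}w\le\min\Big\{1+\frac1{2\sin\theta(x)},\ (1+\kappa)\sqrt{A/\eta}\Big\}.
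\end{equation}
Using $|z|\le x+\eta$, we get $\ve\lesssim\delta_x/\eta+\tau(1+\kappa)\sqrt{B/\eta}$. Finally, Lemma~\ref{scales} gives
\[
\tau^2(1+\kappa)^2B\lesssim A/\cN^2\lesssim\ell_x/\cN_x^2\le\delta_x.
\]

(iv) In this region $w\asymp\sin\vartheta(x)$, $|\zeta'|\asymp w/\ell_x$ and $\tau|z|\lesssim\delta_x$. By \eqref{kw}, also $\tau|z||\kappa-\zeta|\lesssim\delta_xw$, so that $\ve\lesssim\delta_x/\eta$. The bound for $M_\pm$ now follows from (ii), and the bound for $m_-$ from \eqref{shift}.
\end{proof}

\section{Proof of Theorem~\ref{main} (A) and (C)}\label{S3}

The argument of the LHS of \eqref{ratio} lies in $[0,\pi]$ when $\im z>0$. Letting $z$ approach the real axis, we see that the intervals $(q\xi_j,\xi_j)$ are disjoint. In particular, the counting measure $\nu_{\rm zero}$ of the zeros is admissible. Let $\nu_{\rm av}$ be the expected counting measure of the $q$-LUE, so that $h_{\nu_{\rm av}}=\E h_N$. We first dispose of the case of bounded $\cN$.

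\begin{lem}\label{small}
For $\nu=\nu_{\rm zero}$ and $\nu=\nu_{\rm av}$, we have $\nu([0,B])+NF(B)\lesssim1+\cN$. Consequently, $\|h_\nu\|_\infty\lesssim1+\cN$.
\end{lem}

\begin{proof}
The proof of Lemma~\ref{regular} gives $NF(B)\lesssim\cN$. If $\kappa\ge1$, it also gives $N(1-F(B))\lesssim\cN$, so that $N\lesssim\cN$ and the claim is clear.

Suppose that $\kappa<1$. Then $u\le2(1-s)$, and hence $u/\tau\lesssim\sqrt{u(1-s)}/\tau\lesssim\cN$. Let $\nu_0$ be the counting measure of $\{1,q,\dots,q^{N-1}\}$. The $j$-th largest particle, or zero, is at most $q^{j-1}$. Thus $D(t):=(\nu-\nu_0)([0,t])\ge0$. By \eqref{recurrence},
\[
\int_0^1D(t)\,dt=\sum_{n<N}(q^n-b_n)=\frac{us(1-s)}{1-q}.
\]

Put $k=\nu([0,q^{N-1}))$. For $1\le i<N$ we have $D\ge k-i$ on $[q^{N-i},q^{N-i-1})$, an interval of length at least $s(1-q)/q$. Therefore
\[
\tfrac12(k-1)_+^2\le\frac{uq(1-s)}{(1-q)^2}\le\frac{u(1-s)}{\tau^2}\lesssim\cN^2 .
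\]
Since $B\le s(1+u)$, admissibility gives $\nu([0,B])\le k+1+u/\tau\lesssim1+\cN$. The last assertion follows from Lemma~\ref{regular}~(ii) with $x=B$.
\end{proof}

We may now assume that $\cN$ is large, so that $\tau$ is small and $N\ge2$. Let $K$ be a large absolute constant, and let $x$ satisfy $\cN_x\ge K$. By Proposition~\ref{stability}~(iii), $\ve\le\ve_*$ on the segment from $x+iK\delta_x$ to $x+2iB$, and $\int\ve\,d\eta/\eta\lesssim1$ along it. We also use the following fact. If a signed measure $\Sigma$ of total mass zero has distribution function $h$, then $L(z)=\int\log(z-t)\,\Sigma(dt)$ satisfies $\im L=-\pi\mathcal Ph$.

\begin{proof}[Proof of Theorem~\ref{main} (C)]
Let $\nu$ have density $1/(\tau t)$ on $\bigcup_j(q\xi_j,\xi_j)$, and density zero elsewhere. It is admissible, and its distribution function is within $1$ of that of $\nu_{\rm zero}$. By \eqref{ratio}, its Stieltjes transform is the RHS of \eqref{stieltjes} with $M_-$ in place of $\zeta$. For $\Sigma=\nu-N\rho(t)\,dt$ we therefore have
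\[
L'(z)=-\frac1{\tau z}\log\Big(1-\frac{M_--\zeta}{\kappa-\zeta}\Big).
\]
On the vertical segment, Proposition~\ref{stability}~(ii) gives
\[
L'=\frac{\zeta\zeta'}{1-\zeta^2}+O(\ve/\eta).
\]
The main term has the primitive $-\frac12\log(1-\zeta^2)$, whose imaginary part is bounded. On the horizontal segment from $x+2iB$ to $z_*=-8B+2iB$, we have $\ve_0\le5\tau$, and Proposition~\ref{stability}~(i) gives $|L'|\lesssim1/B$. Thus
\[
\mathcal Ph_\nu(x+iK\delta_x)=\mathcal Ph_\nu(z_*)+O(1).
\]
The harmonic measure of $[0,1]$ from $z_*$ is less than $1/10$. Lemma~\ref{tauber} now gives $\|h_\nu\|_\infty\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (A)]
Take $\Sigma=\nu_{\rm av}-\nu_{\rm zero}$. By \eqref{krein},
\[
L'(z)=\Tr P(G-G_0)=-\frac{m_+m_-'}{1-m_+m_-}.
\]
The measures $\sigma_+$ and $\sigma_-$ have masses $A$ and $A/q\le2A$. Hence $|L'|\lesssim A^2/\eta^3$ for $\eta\ge4A$, and $L(x+4iA)=O(1)$.

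For $z=x+i\eta$ with $K\delta_x\le\eta\le4A$, we have $|\zeta|\asymp1$ and $|1-\zeta^2|\asymp w\lesssim1$. Proposition~\ref{stability}~(i) and \eqref{pick} give
\[
L'=-\frac{\zeta\zeta'}{1-\zeta^2}+O(\ve/\eta).
\]
As before, $\im L(x+iK\delta_x)=O(1)$. Together with (C), this shows that the Poisson integral of $\E h_N$ is $O(1)$ at $x+iK\delta_x$. Lemma~\ref{tauber} completes the proof.
\end{proof}

\section{Comparison with a Gaussian field}\label{S4}

In this section $A>0$ and $B\in\R$ are arbitrary, and they define $\zeta$, $\vartheta$ and $\sigma_0$ as before. An \emph{ensemble} is a law \eqref{OPE} in the generality of Subsection~\ref{Sweyl}. Fix $x\in(B-2A,B+2A)$, $\delta>0$ and $C_0\ge1$. Put $\ell=\ell_x$ and $\varsigma=\sin\vartheta(x)$. Our only hypothesis is
\begin{equation}\label{W}
|m_\pm(z)-\zeta(z)|\le C_0\varsigma\Big(\frac\delta\ell+\frac{\delta^2}{\eta^2}\Big)\qquad\text{for }\re z\in I_x,\ \ C_0\delta\le\eta=\im z\le\ell.
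\end{equation}
By \eqref{w}, $|1-\zeta^2|\asymp\varsigma$ and $|\im\zeta|\lesssim\varsigma$ in this region. Constants may now depend on $C_0$, and on $\beta$ where it appears. They never depend on the number of particles.

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Define
\begin{equation}\label{test}
\psi(t)=\chi\Big(\frac{t-x+\ell/2}{\ell/6}\Big),\qquad f_y(t)=\chi\Big(\frac{t-y}\delta\Big)-\psi(t).
\end{equation}
Here $y$ runs over the grid $\cY=\{x-\ell/8+k\delta:0\le k\le n\}$, where $n=\lfloor\ell/(4\delta)\rfloor$. We put
\[
X(f)=\sum_jf(x_j)-\sum_jf(\xi_j),\qquad Z_\beta=\sum_{y\in\cY}e^{\beta X(f_y)}.
\]

\begin{thm}[\textbf{Local maximum}]\label{local}
There is $C=C(C_0)$ such that, if \eqref{W} holds and $\ell/\delta\ge C$, then for either sign and all $r\ge0$,
\[
\PP\Big(\Big|\max_{y\in\cY}\big(\pm X(f_y)\big)-\fm(\ell/\delta)\Big|>r\Big)\le Ce^{-r/C}.
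\]
\end{thm}

\subsection{The comparison principle}
Hats refer to a second ensemble, whose number of particles may be different.

\begin{prop}[\textbf{Comparison of partition functions}]\label{compare}
Suppose that two ensembles satisfy \eqref{W}, and that $\ell/\delta$ is sufficiently large in terms of $C_0$. For each $\beta\in\R$ there is $C=C(C_0,\beta)$ such that
\[
\E\frac{Z_\beta}{Z_\beta+CT}\le\E\frac{\hat Z_\beta}{\hat Z_\beta+T}\qquad\text{for all }T>0.
\]
\end{prop}

We need a standard estimate. Call a smooth function $\phi$ a \emph{symbol} if $|\phi^{(k)}(v)|\lesssim(1+|v|)^{-1-k}$ for $0\le k\le3$.

\begin{lem}\label{HS}
Let $H$ and $H_0$ be bounded self-adjoint operators whose difference has rank at most two. If $\phi$ is a symbol, then
\[
\Big\|\phi\Big(\frac{H-y}r\Big)-\phi\Big(\frac{H_0-y}r\Big)\Big\|_1\lesssim1,
\]
uniformly in $y\in\R$ and $r>0$.
\end{lem}

\begin{proof}
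We may take $y=0$ and $r=1$. The difference of the resolvents at $z$ has rank at most two, so its trace norm is at most $4/|\im z|$. Now apply the Helffer--Sj\"ostrand formula \cite[Section 2.2]{Da95}. The usual almost analytic extension $\tilde\phi$ of order two satisfies $\int|\bar\partial\tilde\phi|\,|\im z|^{-1}d^2z\lesssim1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{compare}]
We divide the proof into five steps.

\smallskip\noindent\textbf{(Step 1) The spectral measures.}
Let $\sigma$ be one of $\sigma_\pm,\hat\sigma_\pm$. We claim that
\begin{equation}\label{discrepancy}
|(\sigma-\sigma_0)((y_1,y_2])|\lesssim\varsigma\delta\qquad\text{for }y_1<y_2\text{ in }I_x .
\end{equation}
We use Pleijel's argument \cite{Pl63}. Let $\Delta$ be the Stieltjes transform of $\sigma-\sigma_0$, and put $\eta=C_0\delta$. Apply the elementary inequality
\[
\Big|\mathbf 1_{v\le0}-\frac1\pi\arccot v+\frac v{\pi(1+v^2)}\Big|\lesssim\frac1{1+v^2}
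\]
with $v=(t-y_k)/\eta$, and integrate in $t$. This bounds the LHS of \eqref{discrepancy} by a constant times
\[
\Big|\int_{y_1}^{y_2}\Delta(y+i\eta)\,dy\Big|+\eta\sum_{k=1,2}\big(|\Delta|+|\im\zeta|\big)(y_k+i\eta).
\]
The second term is $O(\varsigma\delta)$ by \eqref{W}. So is the first, once the path is deformed into the other three sides of the rectangle reaching height $\ell$.

\smallskip\noindent\textbf{(Step 2) A common Hilbert space.}
Let $(\sigma,\hat\sigma)$ be $(\sigma_-,\hat\sigma_-)$ or $(\sigma_+,\hat\sigma_+)$. Let $Q$, $\hat Q$ and $Q_0$ be the quantile functions of $\sigma$, $\hat\sigma$ and $\sigma_0$, with mass measured from the point $x$. The density of $\sigma_0$ is comparable to $\varsigma$ on $I_x$. Hence \eqref{discrepancy} shows that $Q(r)$ and $\hat Q(r)$ are within $O(\delta)$ of $Q_0(r)$, as long as $|Q_0(r)-x|\le\ell/3$.

For those $r$ with $|Q_0(r)-x|\le\ell/4$, we pair $t=Q(r)$ with $\hat t=\hat Q(r\pm C_1\varsigma\delta)$. For a large constant $C_1$, this pairing has the following properties:
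\begin{itemize}
\item $|t-\hat t|\lesssim\delta$, and the sign of $t-\hat t$ can be prescribed;
\item all paired points lie within $\ell/3$ of $x$;
\item all unpaired mass lies at distance at least $\ell/5$ from $x$.
\end{itemize}
Define a measure $\varpi$ on quadruples $(t,\hat t,v,\hat v)$ as the sum of three parts. The first is the paired mass, with $v=\hat v=1$. The second is the unpaired mass of $\sigma$, with $\hat t=t$ and $(v,\hat v)=(1,0)$. The third is the unpaired mass of $\hat\sigma$, with $t=\hat t$ and $(v,\hat v)=(0,1)$.

This produces two measures $\varpi_\pm$. Put $\cH_\pm=L^2(\varpi_\pm)$ and $\cH=\cH_-\oplus\cH_+$, and let $\bP$ be the projection onto $\cH_-$. Since $\sigma_-$ and $\hat\sigma_-$ have finite support, $D=\dim\cH_-$ is finite. Let $\bt,\hat\bt$ be multiplication by $t,\hat t$ on $\cH$, and let $\bv_\pm,\hat\bv_\pm\in\cH_\pm$ be the functions $v,\hat v$. Set
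\[
\bJ=\bt+\bv_-\bv_+^*+\bv_+\bv_-^*,\qquad \hat\bJ=\hat\bt+\hat\bv_-\hat\bv_+^*+\hat\bv_+\hat\bv_-^*.
\]

The spectral measure of $\bv_\pm$ for $\bt$ is $\sigma_\pm$. Hence the cyclic subspace generated by $\bv_-$ and $\bv_+$ under $\bt$ reduces $(\bJ,\bt,\bP)$, and the restriction to it is unitarily equivalent to $(J,J_0,P)$. On its orthogonal complement, $\bJ=\bt$ commutes with $\bP$. By \eqref{andreief}, every positive continuous $\varphi$ satisfies
\begin{equation}\label{moments}
\frac{\det_{\cH_-}\bP\varphi(\bJ)\bP}{\det_{\cH_-}\varphi(\bt)}=\E e^{X(\log\varphi)}.
\end{equation}
The same holds with hats.

From now on $\varphi=e^{\beta f_y}$, with $y\in\cY$. On $[x-\ell/3,x+\ell/3]$ this function is monotone, in a direction depending only on $\beta$. We choose \emph{opposite} signs in the two pairings, in such a way that for all $y\in\cY$,
\begin{equation}\label{signs}
\varphi(\bt)\ge\varphi(\hat\bt)\ \text{ on }\cH_-,\qquad \varphi(\bt)\le\varphi(\hat\bt)\ \text{ on }\cH_+ .
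\end{equation}
Put $g=(\varphi(\bt)-\varphi(\hat\bt))\bP\ge0$. This is multiplication by a bounded function, supported on paired points with $|\hat t-y|\lesssim\delta$.

\smallskip\noindent\textbf{(Step 3) Two trace norm bounds.}
Define
\[
E_1=\big(\varphi(\bJ)-\varphi(\bt)\big)-\big(\varphi(\hat\bJ)-\varphi(\hat\bt)\big),\qquad
E_2=g^{1/2}\big(\varphi(\hat\bJ)^{-1}-\varphi(\hat\bt)^{-1}\big)g^{1/2}.
\]
We claim that $\|E_1\|_1+\|E_2\|_1\lesssim1$. For a constant $K\ge C_0$, we have
\[
\int_{K\delta}^\ell\re\frac{d\eta}{y+i\eta-t}=\arccot\frac{t-y}{K\delta}-\arccot\frac{t-y}\ell .
\]
The two transitions of $f_y$ occur on disjoint intervals, so
\[
\varphi(t)=e^{\beta\chi((t-y)/\delta)}+e^{\beta(1-\psi(t))}-e^\beta.
\]
Subtracting one arccotangent from each transition, we obtain
\begin{equation}\label{decomp}
\varphi(t)=1+\frac{e^\beta-1}\pi\int_{K\delta}^\ell\re\frac{d\eta}{y+i\eta-t}+\phi_1\Big(\frac{t-y}\delta\Big)+\phi_2\Big(\frac{t-y}\ell\Big),
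\end{equation}
where $\phi_1$ and $\phi_2$ are symbols, uniformly in $y$. The same holds for $1/\varphi$, with $-\beta$ in place of $\beta$. By Lemma~\ref{HS}, the symbols contribute $O(1)$ to both trace norms.

It remains to treat the integral. Let $z=y+i\eta$ with $K\delta\le\eta\le\ell$. Write $G$ and $G_0$ for the resolvents of $\bJ$ and $\bt$, and similarly with hats. Formula \eqref{krein} applies to both pairs. By \eqref{W}, $|m_\pm-\zeta|\le2C_0\varsigma\delta/\eta$. If $K$ is large enough, it follows that
\[
\|\mathcal T\|\lesssim\frac1\varsigma,\qquad \|\mathcal T-\hat{\mathcal T}\|\lesssim\frac\delta{\varsigma\eta},\qquad
\|G_0\bv_\pm\|^2=\frac{|\im m_\pm|}\eta\lesssim\frac\varsigma\eta,
\]
and likewise with hats. Moreover,
\[
\|G_0\bv_\pm-\hat G_0\hat\bv_\pm\|^2\lesssim\frac{\delta^2}{\eta^2}\cdot\frac\varsigma\eta+\frac\varsigma\ell .
\]
The first term comes from the paired mass, on which $|\frac1{z-t}-\frac1{z-\hat t}|\lesssim\frac\delta{\eta|z-t|}$. The second comes from the unpaired mass, on which $|z-t|\gtrsim|y+i\ell-t|$.

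These vector bounds also hold at $\bar z$. Since the matrices in \eqref{krein} are $2\times2$, we conclude that
\[
\|(G-G_0)-(\hat G-\hat G_0)\|_1\lesssim\frac1\eta\Big(\frac\delta\eta+\sqrt{\frac\eta\ell}\,\Big).
\]
Similarly, \eqref{discrepancy} gives $\|g^{1/2}\hat G_0\hat\bv_\pm\|^2\lesssim\varsigma\delta/\eta^2$, and therefore
\[
\|g^{1/2}(\hat G-\hat G_0)g^{1/2}\|_1\lesssim\delta/\eta^2.
\]
Both bounds have integral $O(1)$ over $[K\delta,\ell]$. This proves the claim.

\smallskip\noindent\textbf{(Step 4) The operator inequality.}
We use three elementary facts about positive operators $Y_1,Y_2$, where the operators inside determinants are trace class.
\begin{itemize}
\item If $Y_1\le Y_2$, then $\wedge^DY_1\le\wedge^DY_2$.
\item We have $\wedge^D(1+Y_1)\le\det(1+Y_1)$.
\item We have $\det(1+Y_1+Y_2)\le e^{\Tr Y_2}\det(1+Y_1)$.
\end{itemize}
Put $S=\varphi(\hat\bJ)\ge e^{-|\beta|}$. By \eqref{signs}, $\varphi(\bJ)\le S+g+|E_1|$. Factoring out $S^{1/2}$ on both sides, we get
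\[
\wedge^D\varphi(\bJ)\le\det\big(1+S^{-1/2}(g+|E_1|)S^{-1/2}\big)\,\wedge^DS
\le C\det\big(1+g^{1/2}S^{-1}g^{1/2}\big)\,\wedge^DS .
\]
Next, $g^{1/2}S^{-1}g^{1/2}\le g\varphi(\hat\bt)^{-1}+|E_2|$. The last determinant is therefore at most
\[
C\det\big(1+g\varphi(\hat\bt)^{-1}\big)=C\,\frac{\det_{\cH_-}\varphi(\bt)}{\det_{\cH_-}\varphi(\hat\bt)} .
\]
Summing over $y$, we arrive at the inequality $\mathbf Z\le C\hat{\mathbf Z}$ on $\wedge^D\cH$, where
\[
\mathbf Z=\sum_{y\in\cY}\frac{\wedge^De^{\beta f_y(\bJ)}}{\det_{\cH_-}e^{\beta f_y(\bt)}},\qquad
\hat{\mathbf Z}=\sum_{y\in\cY}\frac{\wedge^De^{\beta f_y(\hat\bJ)}}{\det_{\cH_-}e^{\beta f_y(\hat\bt)}} .
\]

\smallskip\noindent\textbf{(Step 5) Conclusion.}
Let $\Omega$ be a unit vector spanning $\wedge^D\cH_-$. Then $\langle\Omega,(\wedge^DH)\Omega\rangle=\det_{\cH_-}\bP H\bP$ for every bounded $H$. Expanding the powers of $\mathbf Z$ and using \eqref{moments}, we find that $\langle\Omega,\mathbf Z^k\Omega\rangle=\E Z_\beta^k$ for all $k$. Both $\mathbf Z$ and $Z_\beta$ are bounded, so the spectral measure of $\mathbf Z$ at $\Omega$ is the law of $Z_\beta$. The same holds with hats, for the same vector $\Omega$.

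Inversion reverses the order of positive operators. Hence
\[
\mathbf Z(\mathbf Z+CT)^{-1}\le\hat{\mathbf Z}(\hat{\mathbf Z}+T)^{-1},
\]
and it remains to evaluate both sides at $\Omega$.
\end{proof}

\subsection{The Gaussian field}
For a smooth function $f$, write $f(B+2A\cos\vartheta)=\sum_{k\ge0}f^{[k]}\cos k\vartheta$. Define
\[
\cG(f)=\frac12\sum_{k\ge1}\sqrt k\,f^{[k]}\gamma_k,\qquad Z^{\cG}_\beta=\sum_{y\in\cY}e^{\beta\cG(f_y)},
\]
where the $\gamma_k$ are independent standard Gaussian variables.

\begin{lem}\label{limit}
Suppose that an ensemble satisfies \eqref{W}, with $\ell/\delta$ sufficiently large. Then for all $T>0$,
\[
\E\frac{Z_\beta}{Z_\beta+CT}\le\E\frac{Z^\cG_\beta}{Z^\cG_\beta+T},\qquad
\E\frac{Z^\cG_\beta}{Z^\cG_\beta+CT}\le\E\frac{Z_\beta}{Z_\beta+T}.
\]
\end{lem}

\begin{proof}
As the second ensemble, take $\hat\omega=\sigma_0$ with $\hat N$ particles. Its recurrence coefficients are the constants $A$ and $B$, so
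\[
\hat m_+=\zeta,\qquad \hat m_-=\zeta\,\frac{1-\zeta^{2\hat N}}{1-\zeta^{2\hat N+2}}.
\]
Thus \eqref{W} holds for all large $\hat N$.

The angles $\vartheta_j=\vartheta(\hat x_j)$ are the eigenangles of a Haar distributed matrix in $\mathrm{USp}(2\hat N)$. By \cite{DS94,DE01}, the centred sums $\sum_j\cos k\vartheta_j$ converge jointly in law to $\frac12\sqrt k\,\gamma_k$. The Christoffel--Darboux formula gives $\operatorname{Var}\hat X(f)\le A^2\|f'\|_\infty^2$. By polynomial approximation, the variables $\hat X(f_y)-\E\hat X(f_y)$ converge jointly in law to $\cG(f_y)$.

The angles have one-point function $\frac1\pi\big(\hat N+\frac12-\frac{\sin(2\hat N+1)\vartheta}{2\sin\vartheta}\big)$, and the zeros are at the angles $k\pi/(\hat N+1)$. Since $f_y$ is smooth and vanishes near the edges,
\[
\E\hat X(f_y)\to-\frac1{2\pi}\int_0^\pi f_y(B+2A\cos\vartheta)\,d\vartheta\in[-\tfrac12,0].
\]
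Now apply Proposition~\ref{compare} in both directions, and let $\hat N\to\infty$.
\end{proof}

We use the following result \cite[Theorem 1.1]{Ac14}. Let $(Y(a))_{a\in[0,1]}$ be a continuous centred Gaussian field such that
\begin{equation}\label{acosta}
\begin{gathered}
\big|\Cov(Y(a),Y(b))+\log\max\{\epsilon,|a-b|\}\big|\le C_Y,\\
\E(Y(a)-Y(b))^2\le C_Y|a-b|/\epsilon\quad\text{if }|a-b|\le\epsilon .
\end{gathered}
\end{equation}
Put $\mathfrak a_\epsilon=\sqrt2\,\pi\,\fm(1/\epsilon)$. Then for small $\epsilon$ and all $r\ge0$,
\begin{equation}\label{acosta2}
\PP(|\max Y-\mathfrak a_\epsilon|\ge r)\le Ce^{-r/C},
\end{equation}
with constants depending only on $C_Y$.

\begin{lem}\label{gauss}
Let $|\beta|\ge50$, and let $\ell/\delta$ be sufficiently large. Then for all $r\ge0$,
\[
\PP\big(\big||\beta|^{-1}\log Z^\cG_\beta-\fm(\ell/\delta)\big|>r\big)\le Ce^{-r/C}.
\]
\end{lem}

\begin{proof}
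By symmetry we may take $\beta>0$. Summing the series $\sum_kk^{-1}\sin k\vartheta\sin k\vartheta'$ gives
\[
\Cov(\cG(f_y),\cG(f_{y'}))=\frac1{2\pi^2}\iint f_y'(t)f_{y'}'(t')\log\frac{4A\sin^2\frac{\vartheta(t)+\vartheta(t')}2}{|t-t'|}\,dt\,dt'.
\]
On $I_x\times I_x$ the logarithm equals $\log(\ell/|t-t'|)+O(1)$. Also, $-f_y'$ is the difference of two probability densities. The first is $O(1/\delta)$ and is supported on $[y,y+\delta]$, and the second is $O(1/\ell)$. Hence the covariance is
\[
\frac1{2\pi^2}\log\frac\ell{\max\{\delta,|y-y'|\}}+O(1).
\]
Let $Y(k/n)$ be the value of $\sqrt2\,\pi\,\cG(f_y)$ at the $k$-th point of $\cY$, and interpolate linearly. Then \eqref{acosta} holds with $\epsilon=1/n$. Since $Z^\cG_\beta$ dominates its largest term, \eqref{acosta2} gives the lower tail.

For the upper tail we bound the level sets by a sprinkling argument, in the spirit of \cite{DZ14}. Let $n_k$ be the number of grid points at which $Y\ge\mathfrak a_\epsilon-k$. Let $W$ be an independent centred Gaussian field with covariance
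\[
\int_{\epsilon e^{-k}}^\epsilon\Big(1-\frac{|a-b|}v\Big)_+\frac{dv}v .
\]
Then $Y+W$ satisfies \eqref{acosta} with $\epsilon e^{-k}$ in place of $\epsilon$, and with a constant independent of $k$. At the grid points, the values of $W$ are independent with variance $k$. For large $k$, each of them exceeds $4k$ with probability at least $e^{-10k}$.

On the event $n_k\ge e^{10k}$, we therefore have
\[
\max(Y+W)\ge\mathfrak a_\epsilon+3k\ge\mathfrak a_{\epsilon e^{-k}}+k
\]
with conditional probability at least $1/2$. By \eqref{acosta2}, $\PP(n_k\ge e^{10k})\le Ce^{-k/C}$.

Let $r$ be a positive integer. Outside an event of probability $Ce^{-r/C}$, we have $\max Y\le\mathfrak a_\epsilon+r$ and $n_k\le e^{10k}$ for all $k\ge r$. With $b=\beta/(\sqrt2\,\pi)\ge11$, this gives
\[
e^{-b\mathfrak a_\epsilon}Z^\cG_\beta\le e^{(b+10)r}+\sum_{k\ge r}e^{10(k+1)-bk}\lesssim e^{(b+10)r}.\qedhere
\]
\end{proof}

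\begin{proof}[Proof of Theorem~\ref{local}]
Lemma~\ref{limit} gives
\[
\PP(Z_\beta\ge CT)\le2\,\E\frac{Z^\cG_\beta}{Z^\cG_\beta+T},\qquad
\PP(Z_\beta\le T)\le2\,\E\frac{CT}{Z^\cG_\beta+CT}.
\]
Take $T=\exp(|\beta|(\fm(\ell/\delta)+2r))$ in the first bound and $T=\exp(|\beta|(\fm(\ell/\delta)-2r))$ in the second. This shows that the conclusion of Lemma~\ref{gauss} also holds for $Z_\beta$. We apply it with $\beta=\pm50$ and $\beta=\pm100$. The theorem then follows from the deterministic inequalities
\[
\frac1{50}\log\frac{Z_{\pm100}}{Z_{\pm50}}\le\max_{y\in\cY}\big(\pm X(f_y)\big)\le\frac1{50}\log Z_{\pm50}.\qedhere
\]
\end{proof}

\section{Proofs of Theorem~\ref{main} (B) and the corollaries}\label{S5}

We return to the $q$-LUE. By Proposition~\ref{stability}~(iv), hypothesis \eqref{W} holds at every point $x$ of the band, with $\delta=\delta_x$ and an absolute constant $C_0$. It remains to control the slowly varying part $\psi$ of the test functions \eqref{test}. Put
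\[
S_x=\sum_j\psi(x_j)-\E\sum_j\psi(x_j),\qquad \Lambda_x=\log(4A/\ell_x)\ge\log2 .
\]
The next bound is of the type proved by Breuer and Duits \cite{BD14}.

\begin{lem}\label{anchor}
If $q\ge1/2$ and $|\beta|\le1$, then $\E e^{\beta S_x}\le\exp(C\beta^2\Lambda_x)$.
\end{lem}

\begin{proof}
Up to a symbol in the variable $(t-x)/\ell_x$, the function $\psi(t)$ equals
\[
\frac1\pi\arccot\frac{t-x}{\ell_x}=\frac12+\frac1\pi\int_{\ell_x}^\infty\re\frac{d\eta}{x+i\eta-t}.
\]
We have $\|G-G_0\|_1\le\min\{4/\eta,2a_N/\eta^2\}$ and $a_N\le2A$. Together with Lemma~\ref{HS}, this gives $\|\psi(J)-\psi(J_0)\|_1\lesssim\Lambda_x$.

Write $\psi(J)=H_0+H_1$, where $H_0$ is block diagonal and $H_1$ is off-diagonal with respect to $P$. Since $\psi(J_0)$ is block diagonal, $\|H_1\|_2^2\le\|H_1\|\,\|H_1\|_1\lesssim\Lambda_x$. In the Duhamel expansion of $Pe^{\beta\psi(J)}P$ about $H_0$, the first order term vanishes. Hence
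\[
\|Pe^{\beta\psi(J)}P-Pe^{\beta H_0}P\|_1\lesssim\beta^2\|H_1\|_2^2 .
\]
Take determinants and use \eqref{andreief}, noting that $\Tr PH_0=\E\sum_j\psi(x_j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (B)]
Suppose first that $\cN$ is bounded. By Lemmas~\ref{regular}~(ii) and~\ref{small}, $\|h_N\|_\infty\le n_B+C$, where $n_B=\#\{j:x_j\le B\}$ has bounded mean. By \eqref{andreief}, $\E e^{n_B}\le\exp((e-1)\E n_B)\lesssim1$, and the claim follows.

Now let $\cN$ be large. Let $K$ be a large absolute constant, and let $\mathcal I$ be the component of $\{x:\cN_x\ge K\}$ containing $B$. By Lemma~\ref{regular}~(ii),
\begin{equation}\label{reduce}
\|h_N\|_\infty\le\sup_{\mathcal I}|h_N|+C.
\end{equation}
Fix $x\in\mathcal I$. Integration by parts, together with parts (A) and (C), gives
\[
X(f_y)=\bar h(y)-S_x+O(1),\qquad \bar h(y):=-\int_0^1\chi'(v)\,h_N(y+\delta_xv)\,dv .
\]
Note that $\bar h(y)$ is an average of $h_N$ over the cell $[y,y+\delta_x]$. Every $t$ with $|t-x|\le\ell_x/10$ has such a cell within distance $2\delta_x$ on each side. By Lemma~\ref{regular}~(i), we obtain
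\begin{gather}
\sup_{|t-x|\le\ell_x/10}|h_N(t)|\le\max_{y\in\cY}|X(f_y)|+|S_x|+C,\label{up}\\
\sup_{t\in\R}\big(\pm h_N(t)\big)\ge\max_{y\in\cY}\big(\pm X(f_y)\big)-|S_x|-C.\label{down}
\end{gather}

For the lower tail, take $x=B$ in \eqref{down}. Then $\cN_B\asymp\cN$ and $\Lambda_B=\log2$, so Theorem~\ref{local} and Lemma~\ref{anchor} give the required bound.

For the upper tail, note that the derivative of $v\mapsto\fm(e^v)$ lies in $[\frac1{4\pi},\frac1\pi]$ for $v\ge1$. Hence Lemma~\ref{scales}~(iii) gives
\[
\fm(\cN_x)\le\fm(\cN)-\frac{\Lambda_x}{8\pi}+C.
\]
Put $r_x=r/2+\Lambda_x/(16\pi)$. By Theorem~\ref{local}, and by Lemma~\ref{anchor} with a small fixed $|\beta|$,
\[
\PP\Big(\max_{y\in\cY}|X(f_y)|>\fm(\cN_x)+r_x\Big)+\PP(|S_x|>r_x)\le Ce^{-(r+\Lambda_x)/C}.
\]
Outside these two events, the LHS of \eqref{up} is at most $\fm(\cN)+r+C$.

We can cover $\mathcal I$ by intervals $\{t:|t-x|\le\ell_x/10\}$ with $x\in\mathcal I$, using $O(1)$ centres with $\Lambda_x\in[k,k+1)$ for each integer $k\ge0$. Summing over the centres and using \eqref{reduce}, we obtain
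\[
\PP\big(\|h_N\|_\infty>\fm(\cN)+r+C\big)\le Ce^{-r/C}.
\]
Since $\fm(\cN+3)=\fm(\cN)+O(1)$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
In this regime $\cN/N$ converges to a positive constant, so $\fm(\cN+3)=\fm(N)+O(1)$. Replacing $\alpha$ by $\alpha+1$ multiplies $\omega$ by $x$, and the zeros of the two polynomials of degree $N$ then interlace \cite[Section I.7]{Ch78}. By Theorem~\ref{main}~(C), this changes $NF$ by $O(1)$. Hence $N\|F-F^{(c)}\|_\infty\lesssim d$.

The zeros of $p_n$ and $p_{n+1}$ also interlace, so the zero counting functions of $p_n$ and $p_N$ differ by at most $|n-N|$. The corollary now follows from Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
Fix $N$ and $\alpha$, and let $q\to1$. Then $\cN=N$ eventually. By \eqref{recurrence}, the recurrence coefficients in the variable $x/\tau$ converge to those of the Laguerre polynomials. The rescaled and normalised measure $\omega$ therefore converges to the gamma distribution, weakly and with all moments. Hence $\{x_j/\tau\}$ converges in law to the LUE. By \eqref{rho}, the rescaled $F$ converges uniformly to the Marchenko-Pastur distribution function.

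For ordered particles, we have
\[
\sup_xh_N(x)=\max_j\big(j-NF(x_j)\big),\qquad \sup_x(-h_N(x))=\max_j\big(NF(x_j)-j+1\big).
\]
These expressions are continuous in the configuration and in $F$, so the bound in Theorem~\ref{main}~(B) passes to the limit with the same constant. Finally, let $\alpha\to\infty$ in the LUE with $N$ fixed. In the variable $(x-\alpha)/\sqrt\alpha$, the ensemble converges to the GUE and the limiting law converges to the semicircle law. The same continuity argument applies.
\end{proof}

\end{document}
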